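\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\bG}{\mathbf{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\rpf}[2]{#1/\!\!/#2}

\begin{document}

\title[A Commensurated Subgroup Theorem]{A Commensurated Subgroup Theorem for \\ Commensurators of Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a commensurated subgroup of an $S$-arithmetic group over a global field is $T$-arithmetic, for some $T\subseteq S$, as soon as it fails to be discrete in one noncompact local factor. This settles the Margulis--Zimmer conjecture for every infinite $S$, and in particular for the groups $\bG(k)$, in all characteristics and with no assumption of isotropy. Along the way, the normal subgroup theorem for irreducible lattices in products of locally compact groups is extended to commensurated subgroups with dense projections. The proof replaces the amenability half of Margulis' strategy by a growth estimate derived from contraction subgroups.
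\end{abstract}

\maketitle

\section{Introduction}

By Margulis' normal subgroup theorem (NST), an infinite normal subgroup of a higher rank $S$-arithmetic group has finite index. In the late 1970's Margulis and Zimmer asked what happens when normality is required only up to finite index. Call $\Lambda<\Gamma$ \emph{commensurated} if $\Lambda\cap\gamma\Lambda\gamma^{-1}$ has finite index in $\Lambda$ for all $\gamma\in\Gamma$. There are new examples, such as $\SL_n(\bbZ)<\SL_n(\bbZ[1/p])$. The Margulis--Zimmer conjecture predicts that all infinite examples are of this kind, that is, $T$-arithmetic for some $T\subseteq S$ (see \cite{SW13}, \cite{FMvL}).

Venkataramana \cite{Ve87} proved the conjecture for arithmetic groups of $\mathbb{Q}$-rank at least two, and Shalom and Willis \cite{SW13} for Chevalley groups over number fields whose integral points form a higher rank lattice. Recently Shalom, Venkataramana and Willis \cite{SVW} extended the latter result from split to isotropic groups, and also treated higher rank Chevalley groups over function fields with $S$ a single place. All of these proofs use unipotent elements.

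The NST needs no unipotents. Moreover, Creutz and Shalom \cite{CS14} showed that higher rank can be traded in it for a dense commensurator, and recovered in this way the normal subgroup theorem for groups of rational points. Our aim is to do the same for commensurated subgroups.

Let $k$ be a global field and $\bG<\mathrm{GL}_N$ a simply connected, absolutely almost simple $k$-group. Write $G_v=\bG(k_v)$, and call the place $v$ \emph{isotropic} if $G_v$ is not compact. Sets of places are always assumed to contain the archimedean ones. A subgroup of $\bG(k)$ is \emph{$S$-arithmetic} if it is commensurable with $\bG(\cO_S)$. Our main result is the following.

\begin{theorem}\label{T:main}
Let $S$ be a finite or infinite set of places, $\Gamma<\bG(k)$ an $S$-arithmetic group, and $\Lambda<\Gamma$ a commensurated subgroup. Assume that $\Lambda$ is not discrete in $G_w$ for at least one isotropic place $w\in S$.

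Then $\Lambda$ is $T$-arithmetic for some $T\subseteq S$.
\end{theorem}

When $S$ is infinite, every infinite commensurated subgroup satisfies the hypothesis.

\begin{corollary}\label{C:inf}
The Margulis--Zimmer conjecture holds over every global field whenever $S$ is infinite. In particular, every commensurated subgroup of $\bG(k)$ is finite or $T$-arithmetic for some set of places $T$.
\end{corollary}

The Corollary covers anisotropic groups, including those which are compact at all real places, such as the spin group of a definite rational quadratic form in five or more variables. It also covers all groups over function fields, down to $\SL_2(\mathbb{F}_q(t))$.

For finite $S$ we do not prove the whole conjecture. Theorem \ref{T:main} shows that a counterexample must be discrete in each noncompact factor separately, and it gives no information when there is only one such factor.

\subsection{Dense Commensurators}

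Greenberg and Shalom asked whether a discrete Zariski dense subgroup with dense commensurator must be a lattice (see \cite{FMvL}, \cite{BFMvL}). Fisher, Mj and van Limbeek \cite{FMvL} answered this for normal subgroups of lattices. Theorem \ref{T:main} contains a version for commensurated subgroups of arithmetic lattices, with no rank assumption.

\begin{corollary}\label{C:GS}
Let $T$ be finite, $\Gamma_0<\bG(k)$ a $T$-arithmetic group, and $\Lambda<\Gamma_0$ an infinite subgroup. If the commensurator of $\Lambda$ in $\bG(k)$ contains $\Gamma_0$ with infinite index, then $\Lambda$ has finite index in $\Gamma_0$.
\end{corollary}

Here $\Gamma_0$ may be a cocompact lattice on a Bruhat--Tits tree, or a lattice which is not finitely generated, such as $\SL_2(\mathbb{F}_q[t])$. Combined with a short argument from \cite{SVW}, the Corollary also settles the case of $\SL_2(\bbZ[1/p])$, which is left open there (see Section \ref{S:cor}).

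\subsection{Irreducible Lattices in Products of Groups}

A large part of the proof uses no algebraic structure. It yields the following analogue of the NST of Bader and Shalom \cite{BS06}.

\begin{theorem}\label{T:prod}
Let $G_1,G_2$ be locally compact, second countable, compactly generated groups having no nonzero continuous homomorphism to $\bbR$. Let $\Gamma<G_1\times G_2$ be a cocompact lattice, or more generally a square integrable one, and let $\Lambda<\Gamma$ be commensurated.

If every finite index subgroup of $\Lambda$ projects densely to both factors, then $\Lambda$ has finite index in $\Gamma$.
\end{theorem}

\subsection{On the Approach}

As proposed by Margulis and Zimmer (see \cite{SW13}), we view $\Lambda$ as the preimage of a compact open subgroup $U$ under a dense homomorphism from $\Gamma$ to a totally disconnected group $H$. Theorem \ref{T:prod} then has two halves. One says that $H$ has property (T), and rests on Shalom's work on reduced cohomology \cite{Sha00}. The other says that the index $[U:U\cap hUh^{-1}]$ grows subexponentially in $h$. Together they give an invariant vector for the conjugation representation on $L^2(H)$, and hence a normal subgroup commensurable with $\Lambda$.

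Baumgartner and Willis \cite{BW04} computed the scale \cite{Wi94} of an automorphism from its contraction group. We prove a version of their formula for cocycles. The resulting contraction subgroups depend on only one factor of the ambient product, and density forces them to have large normalizers, much as in the last step of the Contractive Factor Theorem of \cite{CS14}.

For Theorem \ref{T:main}, a commutator argument in the manner of Zassenhaus spreads non-discreteness from one place to the others. When $\Lambda$ is bounded at $w$, contraction subgroups split $G_w$ off $H$, which brings us back to the case of a dense projection.

\section{Contraction Subgroups}

Locally compact groups are assumed second countable, and t.d.l.c.\ means totally disconnected and locally compact. If $\Lambda$ is commensurated in a countable group $\Gamma$, the closure $\rpf{\Gamma}{\Lambda}$ of $\Gamma$ in $\mathrm{Sym}(\Gamma/\Lambda)$ is t.d.l.c., and has a compact open subgroup whose preimage is $\Lambda$ \cite[Section 3]{SW13}.

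A locally compact group is \textbf{locally elliptic} if each of its compact subsets lies in a compact subgroup. By a theorem of Platonov, every locally compact group has a largest closed locally elliptic normal subgroup, called its locally elliptic radical, and the quotient by it has trivial radical \cite[Section 4.D]{CH16}.

In a t.d.l.c.\ group, the closure of an increasing union of compact subgroups $W_n$ is locally elliptic. Indeed, let $B$ be a compactly generated open subgroup of the closure, $V<B$ a compact open subgroup, and $Q=VQV$ a compact symmetric generating set of $B$. For large $n$ we have $Q=\Sigma V$ with $\Sigma\subseteq W_n$. Then $Q^j=\Sigma^jV$ for all $j$, so $B\subseteq W_nV$ is compact.

\subsection{Equivariant Maps}

\begin{lemma}\label{L:equiv}
Let $q:M\to L$ be a continuous homomorphism of locally compact groups, and let $M$ act continuously on a compact metrizable space $Z$. Let $\varphi:L\to Z$ be measurable, and assume that $\varphi(q(\gamma)x)=\gamma\varphi(x)$ a.e., for all $\gamma$ in a dense subgroup of $M$. Then $\ker q$ fixes $\varphi(x)$ for almost every $x$.
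\end{lemma}
\begin{proof}
The formula $(h\varphi)(x)=h\varphi(q(h)^{-1}x)$ defines an action of $M$ on classes of measurable maps, continuous for local convergence in measure. So $\varphi$ is fixed by all of $M$. Apply this to a countable dense subset of $\ker q$.
\end{proof}

\subsection{Stationary Sequences of Compact Open Subgroups}

Let $H$ be t.d.l.c. For a compact subgroup $V$ and an open subgroup $V'$ put
\[
d(V,V')=\log[V:V\cap V'].
\]
On compact open subgroups $d$ satisfies the triangle inequality, and it is symmetric on pairs of equal Haar measure. For a closed subgroup $A$ with Haar measure $m_A$, and compact open $V,V'$, put
\[
\beta_A(V,V')=\log\frac{m_A(A\cap V)}{m_A(A\cap V')}=d(A\cap V,V')-d(A\cap V',V).
\]
Then $|\beta_A(V,V')|\le d(V,V')+d(V',V)$. The number $\beta_A(V,V')$ depends only on which cosets of $V\cap V'$ in $V\cup V'$ meet $A$, and these cosets are compact and open. So it is continuous in $A$ along decreasing intersections, and along closures of increasing unions.

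Call a random sequence $(V_n)_{n\ge0}$ of compact open subgroups \textbf{stationary up to conjugation} if every Borel function of the sequence which is invariant under simultaneous conjugation has the same distribution on $(V_n)$ as on $(V_{n+1})$. Its \textbf{contraction subgroup} is
\[
A=\overline{\textstyle\bigcup_n W_n},\qquad\text{where } W_n=\textstyle\bigcap_{j\ge n}V_j .
\]
As noted above, $A$ is locally elliptic.

\begin{lemma}\label{L:BW}
If $(V_n)$ is stationary up to conjugation and $d(V_0,V_1)+d(V_1,V_0)$ is integrable, then
\[
\bbE\,\beta_A(V_1,V_0)=\lim_{n\to\infty}\frac1n\,\bbE\,d(V_n,V_0).
\]
\end{lemma}
\begin{proof}
Write $V_{i,n}=V_i\cap\dots\cap V_n$. The numbers $c_n=\bbE\,d(V_{1,n},V_0)$ decrease to $c=\bbE\,d(W_1,V_0)$. By stationarity and multiplicativity of the index,
\[
\bbE\log[V_n:V_{0,n}]=c_1+\dots+c_n,\qquad \bbE\log[W_n:W_0]=nc .
\]
Since $W_n\cap V_{0,n}=W_0$, the image of $W_n$ in the finite set $V_n/V_{0,n}$ has density $[W_n:W_0]/[V_n:V_{0,n}]$. Its image in the quotient $V_n/(V_n\cap V_0)$ has at least this density. Hence
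\[
0\le d(V_n,V_0)-d(W_n,V_0)\le\log[V_n:V_{0,n}]-\log[W_n:W_0],
\]
and $u_n=\bbE\,d(W_n,V_0)$ equals $\bbE\,d(V_n,V_0)+o(n)$. On the other hand, by stationarity,
\[
u_n-u_{n-1}=\bbE\big(d(W_n,V_0)-d(W_n,V_1)\big)=\bbE\,\beta_{W_n}(V_1,V_0).
\]
This tends to $\bbE\,\beta_A(V_1,V_0)$ by dominated convergence.
\end{proof}

\subsection{Lattices in Products}\label{S:latt}

Let $\Gamma<G$ be a lattice, and give $\Omega=\Gamma\backslash G$ its invariant probability measure. For a Borel fundamental domain $\cF$, define $\gamma(x)\in\Gamma$ by $x\in\gamma(x)\cF$. The lattice is \textbf{square integrable} if it is finitely generated and $\cF$ can be chosen so that, for every $g\in G$, the word length $|\gamma(x)^{-1}\gamma(xg)|$ is in $L^2(\Omega)$. Cocompact lattices in compactly generated groups are square integrable.

The integral of this word length is a measurable, symmetric, subadditive function of $g$, so it is bounded on compact sets. It follows that $|\gamma(y)|$ is locally integrable on $G$. Indeed, if $B$ is compact and $\cF_0\subseteq\cF$ is bounded and of positive measure, then
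\[
\mathrm{vol}(\cF_0)\int_B|\gamma(y)|\,dy\le\int_{\cF_0^{-1}B}\int_{\cF}|\gamma(xg)|\,dx\,dg<\infty .
\]

Let $\rho:\Gamma\to H$ be a homomorphism to a t.d.l.c.\ group, and $U<H$ a compact open subgroup. Write $U^h=hUh^{-1}$ and $U^\gamma=U^{\rho(\gamma)}$, and set
\[
U_x=U^{\gamma(x)},\qquad m(g)=\int_\Omega d(U_{xg},U_x)\,dx .
\]
Since $d(U^\gamma,U^{\gamma'})\le C|\gamma^{-1}\gamma'|$, the function $m$ is bounded on compact sets. It is also subadditive.

\begin{proposition}\label{P:field}
Let $\Gamma<G=G'\times L$ be a square integrable lattice, with $\rho$ and $U$ as above. Let $\mathbf g=(g_1,g_2,\dots)$ be a stationary process with values in a finite subset of $L$. Then there are closed locally elliptic subgroups $A(x,\mathbf g)<H$, depending measurably on $x\in G$ and $\mathbf g$, such that:
\begin{enumerate}[{\normalfont(i)}]
\item $A(\gamma x,\mathbf g)=\rho(\gamma)A(x,\mathbf g)\rho(\gamma)^{-1}$ for $\gamma\in\Gamma$;
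\item for each $\mathbf g$, the map $A(\cdot,\mathbf g)$ agrees a.e.\ with a function of the $L$-coordinate;
\item $\displaystyle \bbE\int_\Omega\beta_{A(x,\mathbf g)}(U_{xg_1},U_x)\,dx=\lim_{n\to\infty}\frac1n\,\bbE\,m(g_1\cdots g_n)$.
\end{enumerate}
\end{proposition}
\begin{proof}
The transformation $\theta(x,\mathbf g)=(xg_1,(g_2,g_3,\dots))$ preserves the product of the measure on $\Omega$ with the law of $\mathbf g$. Enumerate a countable dense subgroup of $G'$ as $z_1=e,z_2,\dots$, and put $U_{j,x}=U_{xz_1}\cap\dots\cap U_{xz_j}$. The function $d(U_x,U_{j,x})$ is integrable on $\Omega$. Let $A_j(x,\mathbf g)$ be the contraction subgroup of the sequence $V_n=U_{j,xg_1\cdots g_n}$. It satisfies (i), and $A_j\circ\theta=A_j$.

We claim that $A_j$ satisfies (iii). The difference $\bbE\,d(V_n,V_0)-\bbE\,m(g_1\cdots g_n)$ is bounded in $n$, so by Lemma \ref{L:BW} the right side of (iii) is the mean of $\beta_{A_j}(V_1,V_0)$. Moreover,
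\[
\beta_{A_j}(U_{xg_1},U_x)-\beta_{A_j}(V_1,V_0)=\psi\circ\theta-\psi,
\]
where $\psi=\beta_{A_j}(U_x,U_{j,x})$ is integrable. This proves the claim.

The groups $A_j$ decrease with $j$. Their intersection $A$ satisfies (i), and satisfies (iii) by dominated convergence. Given $i$ and $j$, there is $j'$ with $U_{j',y}\subseteq U_{j,yz_i}$ for all $y$. As $z_i$ commutes with $L$, this gives $A(x,\mathbf g)\subseteq A(xz_i,\mathbf g)$, and equality follows on using $z_i^{-1}$. Invariance under a dense subgroup of $G'$ implies (ii).
\end{proof}

\section{Irreducible Lattices in Products of Groups}

We deduce Theorem \ref{T:prod} from the next result, which allows more factors for later use.

\begin{proposition}[The Reduction Step]\label{P:red}
Let $G_1,\dots,G_r$, $r\ge2$, be compactly generated locally compact groups having no nonzero continuous homomorphism to $\bbR$. Let $\Gamma<G_1\times\dots\times G_r$ be a square integrable lattice which projects densely to every proper subproduct. Let $\rho:\Gamma\to H$ be a homomorphism to a t.d.l.c.\ group such that $\Gamma$ has dense image in $H\times G_i$ for each $i$.

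Then $H$ has property (T) and has a compact open normal subgroup.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T:prod} assuming Proposition \ref{P:red}]
Let $H=\rpf{\Gamma}{\Lambda}$. The preimage of each open subgroup of $H$ contains a finite index subgroup of $\Lambda$, so it is dense in $G_i$. Thus $\Gamma$ is dense in $H\times G_i$. Let $N$ be the preimage of a compact open normal subgroup of $H$. It is commensurable with $\Lambda$, and $\Gamma/N$ has property (T). By \cite[Theorem 1.3]{BS06}, a quotient $\Gamma/N$ of a lattice with dense projections is amenable when the quotients of $G_1$ and $G_2$ by the closures of $N$ are amenable. Here those quotients are trivial, so $\Gamma/N$ is finite.
\end{proof}

We use two results of Shalom \cite[Theorems 6.1 and 4.1]{Sha00}.
\begin{enumerate}[(S1)]
\item A compactly generated locally compact group without property (T) has a unitary representation with $\overline{H^1}\ne0$.
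\item Let $\Gamma$ be a lattice as in Proposition \ref{P:red}, and $\pi$ a unitary representation with $\overline{H^1}(\Gamma,\pi)\neq0$. Then some subrepresentation of $\pi$ comes, through the projection to some $G_i$, from a continuous representation $\pi_i$ with $\overline{H^1}(G_i,\pi_i)\ne0$.
\end{enumerate}
For trivial $\pi$, (S2) shows that $\Hom(\Gamma,\bbR)=0$. Hence $H$ is unimodular. It is compactly generated, since $\Gamma$ is finitely generated. Fix a compact open subgroup $U$, of Haar measure one, and a compact symmetric generating set $Q=UQU$ containing $U$.

\begin{proof}[Proof of Proposition \ref{P:red} from Propositions \ref{P:growth} and \ref{P:T} below]
By Proposition \ref{P:T}, $H$ has property (T). Let $\pi$ be the conjugation representation of $H$ on $L^2(H)$, and $\mu$ the normalized Haar measure on $Q$. We have $\langle\pi(h)1_U,1_U\rangle=e^{-d(U^h,U)}$. So Proposition \ref{P:growth} gives $\langle\pi(\mu)^n1_U,1_U\rangle\ge e^{-o(n)}$, and $\|\pi(\mu)\|=1$. Thus $\pi$ has almost invariant vectors \cite[Appendix G.4]{BHV08}, and therefore an invariant unit vector $f$.

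The matrix coefficient of $f$ in the left regular representation is continuous, vanishes at infinity, and is invariant under conjugation. So $H$ has a compact conjugation invariant neighborhood of the identity. If $V$ is a compact open subgroup inside it, the indices $[V^h:V^h\cap V]$ are bounded. By the theorem of Schlichting and Bergman--Lenstra \cite{BL89}, some normal subgroup of $H$ is then a finite extension of a finite intersection of conjugates of $V$. This subgroup is compact and open.
\end{proof}

\subsection{The Growth Half}

We first bound the growth on average, using density in a single factor.

\begin{lemma}\label{L:mean}
Let $\Gamma<G'\times L$ be a square integrable lattice with $\Hom(\Gamma,\bbR)=0$, and let $\rho$, $U$ and $m$ be as in Section \ref{S:latt}. If $\Gamma$ has dense image in $H\times L$, then $\max_{g\in F^n}m(g)=o(n)$ for every finite $F\subseteq L$.
\end{lemma}
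\begin{proof}
Let $\alpha=\lim\frac1n\max_{F^n}m$. Choose a word of length $n$ attaining the maximum, repeat it periodically, and start reading at a uniformly random position. Let $\mathbf g$ be a weak limit point of these stationary processes. Cut the chosen words into blocks of length $j$ in each of the $j$ possible ways. Subadditivity of $m$ then shows that $\bbE\,m(g_1\cdots g_j)\ge j\alpha$.

Take $A(x,\mathbf g)$ from Proposition \ref{P:field}. Apply Lemma \ref{L:equiv} to the projection $H\times L\to L$, with $Z$ the Chabauty space of closed subgroups of $H$. It shows that $A=A(x,\mathbf g)$ is almost surely normal in $H$. Then $\gamma\mapsto\beta_A(U^\gamma,U)$ is a homomorphism $\Gamma\to\bbR$, and so vanishes. By Proposition \ref{P:field}(iii), $\alpha=0$.
\end{proof}

\begin{proposition}\label{P:growth}
Under the assumptions of Proposition \ref{P:red}, $\max_{h\in Q^n}d(U^h,U)=o(n)$.
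\end{proposition}
\begin{proof}
Put $L=G_r$ and $G'=G_1\times\dots\times G_{r-1}$, and write $\gamma=(\gamma',\gamma_L)$. Fix compact symmetric identity neighborhoods $B\subseteq L$ and $B'\subseteq G'$.

Given $b\in B$ and $q\in Q$, density in $H\times L$ provides $s\in\Gamma$ with $\rho(s)U=qU$ and with $bs_L$ in the interior of $B$. By compactness, $s$ can always be taken from one finite set $\Sigma$. By induction, every $h\in Q^n$ satisfies $hU=\rho(s_1\cdots s_n)U$, where $s_i\in\Sigma$ and all the partial products $s_1\cdots s_i$ have $L$-coordinate in $B$.

Let $\epsilon>0$. By Lemma \ref{L:mean} for $G_1,\dots,G_{r-1}$ and subadditivity, there is $M\ge1/\epsilon$ such that $m\le\epsilon M$ on the compact set
\[
K=B'\,\{\gamma':\gamma\in\Sigma^M\}\,B'\subseteq G'.
\]
It suffices to consider $n=tM$. Given $h\in Q^n$, put $\gamma_j=s_1\cdots s_{jM}$ for $0\le j\le t$. Choose $b\in B$ and $b_0,\dots,b_t\in B'$ uniformly and independently, and set $y_j=(\gamma_j'b_j,b)$. The point $\gamma_j^{-1}y_j$ has bounded density on the compact set $B'\times B^2$. So the pair $(\Gamma y_j,\,y_j^{-1}y_{j+1})$ takes values in $\Omega\times K$, and has density at most a constant $C$ independent of $h$, $t$ and $j$.

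Write $D_g(x)=d(U_{xg},U_x)$. The group $L$ is ergodic on $\Omega$, because $\Gamma$ is dense in $G'$. Apply the mean ergodic theorem to Ces\`aro averages of convolution powers of the uniform measure on a compact symmetric generating neighborhood in $L$. With dominated convergence, it gives a compactly supported probability measure $\nu$ on $L$ such that
\[
C\int_K\int_\Omega\Big|\int_L D_g(xl)\,d\nu(l)-m(g)\Big|\,dx\,dg\le1 .
\]
Let $l$ have law $\nu$, independently of the previous choices. As $l$ commutes with $y_j^{-1}y_{j+1}$,
\[
\bbE\,d(U_{y_{j+1}l},U_{y_jl})\le\epsilon M+1\le2\epsilon M .
\]
The points $\gamma_j^{-1}y_jl$ have bounded density on a fixed compact set. Since $|\gamma(y)|$ is locally integrable, $\bbE\,d(U_{y_jl},U^{\gamma_j})$ is at most a constant $C'$ independent of $h$, $t$ and $j$. The triangle inequality now gives $d(U^h,U)=d(U^{\gamma_t},U)\le2\epsilon n+2C'$.
\end{proof}

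\subsection{The Property (T) Half}

Reduced cohomology classes need not survive restriction to a subgroup. We show that they do here by choosing a measure on $\Gamma$ which imitates a $U$-bi-invariant measure on $H$. Measures of this kind are studied in \cite{BHO23}.

\begin{proposition}\label{P:T}
Under the assumptions of Proposition \ref{P:red}, $H$ has property (T).
\end{proposition}
\begin{proof}
Suppose not, and take $\pi$ with $\overline{H^1}(H,\pi)\neq0$ from (S1). Every cocycle is cohomologous to one vanishing on $U$. Such cocycles are constant on the cosets $hU$, and form a Hilbert space for $\|b\|^2=\int_Q\|b(q)\|^2dq$. Convergence in this norm implies uniform convergence on compact sets. So this space contains some $b\ne0$ orthogonal to the coboundaries of all $U$-fixed vectors $\xi$. As $\pi(q)^{-1}b(q)=-b(q^{-1})$, this means that
\[
0=\int_Q\langle b(q),\pi(q)\xi-\xi\rangle\,dq=-2\Big\langle\int_Qb(q)\,dq,\ \xi\Big\rangle .
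\]
The vector $\int_Qb$ is itself $U$-fixed, so it vanishes.

By unimodularity, a double coset $UqU$ contains equally many left and right cosets of $U$. Each of the former meets each of the latter in a nonempty open set. So there is a finite $\Sigma\subseteq\rho(\Gamma)$ with $Q=\bigsqcup_{s\in\Sigma}sU=\bigsqcup_{s\in\Sigma}Us$. As $Q$ is symmetric, both $\sum b(s)$ and $\sum b(s^{-1})$ equal $\int_Qb=0$. Therefore
\[
\sum_{s\in\Sigma}\langle b(s),\pi(s)\xi-\xi\rangle=0\quad\text{for \emph{every} vector }\xi,
\]
while $\sum\|b(s)\|^2>0$. Thus $b\circ\rho$ is not a limit of coboundaries.

Take $\pi_i$ from (S2). On its space the continuous representations $\pi$ of $H$ and $\pi_i$ of $G_i$ agree on $\Gamma$. By density, $\pi(h)=\pi_i(g)$ there for all $(h,g)\in H\times G_i$. So $\pi_i$ is trivial, and its cocycles are homomorphisms of $G_i$ to a Hilbert space. These vanish, a contradiction.
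\end{proof}

\section{Proof of the Main Theorem}

We return to the notation of the Introduction, and use the following standard facts, for which \cite{Ma91} is a general reference.
\begin{enumerate}[({A}1)]
\item If $v$ is isotropic, every proper normal subgroup of $G_v$ is finite and central, and every proper open subgroup is compact \cite{Pr82}.
\item If $T$ is finite and contains an isotropic place, then $\bG(k)$ is dense in the restricted product of the $G_v$, $v\notin T$ (strong approximation; see \cite{Pr77} for function fields).
\item Let $S$ be finite with at least two isotropic places, and let $G$ be the product of the $G_v$ over these places. An $S$-arithmetic group $\Gamma$ is a finitely generated lattice in $G$, dense in every proper subproduct. Its infinite normal subgroups have finite index; in particular $\Hom(\Gamma,\bbR)=0$.
\item In the situation of (A3), $\Gamma$ is quasi-isometrically embedded in $G$ \cite{LMR00}, and the word length $|\cdot|_G$ is square integrable on a suitable fundamental domain $\cF$. Hence $\Gamma$ is square integrable \cite[Section 2]{Sha00}.
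\end{enumerate}
With $\cF$ as in (A4), put $\hgt(x)=|\gamma(x)^{-1}x|_G$, so that $\hgt\in L^2(\Omega)$.

\begin{lemma}\label{L:basic}
Let $\Lambda<\bG(k)$ be infinite, and commensurated by a Zariski dense $\Gamma<\bG(k)$.
\begin{enumerate}[{\normalfont(a)}]
\item $\Lambda$ is Zariski dense and contains a nonabelian free group.
\item Let $v$ be isotropic. If $\Gamma$ is dense in $G_v$ and $\Lambda$ is not discrete there, then the closure of $\Lambda$ is open. It is therefore compact or all of $G_v$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The identity component of the Zariski closure of $\Lambda$ is nontrivial and normalized by $\Gamma$, so it is $\bG$. If $\Lambda$ had no nonabelian free subgroup, it would be solvable-by-locally finite \cite{Ti72}, hence torsion by Zariski density. But torsion elements of $\mathrm{GL}_N(k)$ have bounded order, so they are not Zariski dense in $\bG$.

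(b) In characteristic zero the closure is a real or $p$-adic Lie group. Its Lie algebra is nonzero and $\Gamma$-invariant, hence is that of $G_v$.

In positive characteristic, let $M$ be a compact open subgroup of the closure. It is infinite and commensurated by $\Gamma$, hence Zariski dense as in (a). Pink \cite[Theorem 0.2 and Section 3]{Pi98} attaches canonically to a compact Zariski dense $M$ a closed subgroup $Y<G_v$, the image of the points of a simply connected group over a closed subfield of $k_v$. The closure of $[M,M]$ is open in $Y$, and $Y$ does not change when $M$ is replaced by an open subgroup. So $\Gamma$ normalizes $Y$, and $Y=G_v$ by (A1). Thus $M$ is open.
\end{proof}

The next lemma is due to Venkataramana (see \cite{LZ89}, \cite{FMvL}).

\begin{lemma}\label{L:venky}
Let $T_0$ be finite. A subgroup $\Delta<\bG(k)$ containing an infinite $T_0$-arithmetic group is $T$-arithmetic, where $T$ is the union of $T_0$ and the set of places at which $\Delta$ is unbounded.
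\end{lemma}
\begin{proof}
By (A2), the closure $\overline\Delta$ in the restricted product of the $G_v$, $v\notin T_0$, is open. For $v\in T\setminus T_0$ its projection is $G_v$ by (A1), and normalizes the open subgroup $\overline\Delta\cap G_v$. So $G_v<\overline\Delta$. For $v\notin T$ the projection is compact, and for almost all such $v$ it equals the maximal compact subgroup $\bG(\cO_v)$. Hence $\bG(k)\cap\overline\Delta$ is $T$-arithmetic. This group lies in $\Delta\cdot\bG(\cO_{T_0})$, so it contains $\Delta$ with finite index.
\end{proof}

Theorem \ref{T:main} reduces to the following two statements. In both, $S$ is finite, $\Gamma$ is $S$-arithmetic, $\Lambda<\Gamma$ is infinite and commensurated, and $w\in S$ is isotropic. Their hypotheses imply that $\Gamma$ is not discrete in $G_w$, so (A3) and (A4) apply.

\begin{proposition}\label{P:dense}
Suppose that $\Lambda$ is dense in $G_w$. Then $\Lambda$ is not discrete in $G_v$ for any isotropic $v\in S$. If moreover it is unbounded at all these places, then it has finite index in $\Gamma$.
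\end{proposition}

\begin{proposition}\label{P:bdd}
Suppose that $w$ is nonarchimedean, and that $\Lambda$ is bounded at $w$ and unbounded at the other isotropic places of $S$. Then $\Lambda$ is $(S\setminus\{w\})$-arithmetic.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T:main} assuming Propositions \ref{P:dense} and \ref{P:bdd}]
Suppose first that $w$ is nonarchimedean. Then $\Lambda\cap\bG(\cO_{S\setminus\{w\}})$ is infinite and commensurated, so it has an element of infinite order by Lemma \ref{L:basic}(a). Hence $\Lambda_0=\Lambda\cap\bG(\cO_{T_0})$ is infinite for some finite $T_0\subseteq S\setminus\{w\}$, which we take minimal. By minimality, $\Lambda_0$ is unbounded at the nonarchimedean places of $T_0$. By Lemma \ref{L:basic}(b) it is also unbounded at the isotropic archimedean places, where $G_v$ has no compact open subgroup. Proposition \ref{P:bdd}, applied in $\Gamma\cap\bG(\cO_{T_0\cup\{w\}})$, shows that $\Lambda_0$ is $T_0$-arithmetic. Now apply Lemma \ref{L:venky} to $\Lambda$.

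If $S$ is infinite, we may always take $w$ nonarchimedean. Indeed, an element of infinite order in $\Lambda$ is integral at almost all places, and almost all places are isotropic.

Finally, let $S$ be finite and $w$ archimedean. Then $\Lambda$ is dense in $G_w$ by Lemma \ref{L:basic}(b), so it is discrete at no isotropic place of $S$ by Proposition \ref{P:dense}. If one of these places is nonarchimedean, we are in the first case. Otherwise $\Lambda$ is dense at each of them, and has finite index by Proposition \ref{P:dense}.
\end{proof}

\subsection{The Dense Case}

\begin{proof}[Proof of Proposition \ref{P:dense}]
Let $H=\rpf{\Gamma}{\Lambda}$, and let $U$ be the closure of $\Lambda$. By (A1), all finite index subgroups of $\Lambda$ are dense in $G_w$, so $\Gamma$ is dense in $H\times G_w$. Fix an isotropic $v\in S\setminus\{w\}$. We first find $c>0$ and $\gamma_n\in\Gamma\setminus\{1\}$ with
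\begin{equation}\label{E:small}
\|\gamma_n-1\|_v=O(e^{-cn})\qquad\text{and}\qquad[\Lambda:\Lambda\cap\gamma_n^{-1}\Lambda\gamma_n]=e^{o(n)} .
\end{equation}

Let $F$ be a basis of a discrete free subgroup of rank two in $G_w$. By Lemma \ref{L:mean}, $\delta_n=\max_{F^n}m$ is $o(n)$. Choose a bounded set $\cF_0\subseteq\cF$ of measure at least $9/10$. For each $g\in F^n$, the set of $x\in\cF_0$ with
\[
xg\in\Gamma\cF_0\qquad\text{and}\qquad d(U_{xg},U)\le10\delta_n
\]
has measure at least $7/10$. So a single $x\in\cF_0$ satisfies these conditions for at least $2^{n-1}$ elements $g$. For these $g$ the map $g\mapsto\gamma(xg)$ has fibers of bounded size, since $\gamma(xg)=\gamma(xg')$ forces $g^{-1}g'\in\cF_0^{-1}\cF_0$. Its values lie in $\cF_0g\cF_0^{-1}$, so they stay in a fixed bounded subset of $G_v$. Such a set is covered by $O(r^{-D})$ balls of radius $r$, for some $D$. Hence two distinct values $\gamma,\gamma'$ are exponentially close at $v$. Then $\gamma_n=\gamma^{-1}\gamma'$ satisfies \eqref{E:small}, because $d(U^{\gamma_n},U)\le20\delta_n$. For large $n$ it is not central, as the center is finite.

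Next, there is a finite set $E\subseteq\Gamma$ such that for any noncentral $a,b\in\bG(\bar k)$, some conjugate $sbs^{-1}$ with $s\in E$ does not commute with $a$. Indeed, the conjugates of $b$ generate $\bG(\bar k)$, so by Zariski density this holds with $\Gamma$ in place of $E$. And the intersection of the Zariski closed sets $\{(a,b):[a,sbs^{-1}]=1\}$, $s\in\Gamma$, equals a finite subintersection.

Let $\Phi<\Lambda$ be free of rank two. The elements $\lambda\in\Phi$ with $s\lambda s^{-1}\in\Lambda\cap\gamma_n^{-1}\Lambda\gamma_n$ for all $s\in E$ form a subgroup of index $e^{o(n)}$. As $\Phi$ grows exponentially, this subgroup has a nontrivial element $\lambda$ of length $o(n)$. Choose $s\in E$ so that $\lambda_n=s\lambda s^{-1}$ does not commute with $\gamma_n$. Then
\[
(\gamma_n\lambda_n\gamma_n^{-1})\lambda_n^{-1}=\gamma_n(\lambda_n\gamma_n^{-1}\lambda_n^{-1})
\]
is a nontrivial element of $\Lambda$. It tends to $1$ in $G_v$ by \eqref{E:small}, since $\|\lambda_n^{\pm1}\|_v\le e^{o(n)}$. So $\Lambda$ is not discrete in $G_v$.

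If $\Lambda$ is unbounded at every isotropic $v\in S$, then by Lemma \ref{L:basic}(b) and (A1) all its finite index subgroups are dense in each of these $G_v$. By Proposition \ref{P:red}, $\Lambda$ is commensurable with a normal subgroup of $\Gamma$, which has finite index by (A3).
\end{proof}

\subsection{The Bounded Case}

Assume the hypotheses of Proposition \ref{P:bdd}, and write $G=G'\times G_w$. Let $H$ be the closure of the diagonal image of $\Gamma$ in $(\rpf{\Gamma}{\Lambda})\times G_w$, with the natural maps $\rho:\Gamma\to H$ and $p:H\to G_w$. The closure $U$ of $\rho(\Lambda)$ is compact and open in $H$, and $\rho^{-1}(U)=\Lambda$. By Lemma \ref{L:basic}(b), $p(U)$ is open, so $p$ is open and onto. Put $R=\ker p$.

It suffices to prove that \emph{$R$ is compact}. For then $p^{-1}(\bG(\cO_w))$ is a compact open subgroup, and $\Lambda$ is commensurable with its preimage $\Gamma\cap\bG(\cO_w)$.

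The following lemma is immediate if $\Gamma\cap\bG(\cO_w)$ is finitely generated, but that can fail in positive characteristic. The passage from horoballs to balls in its proof follows Bieri and Geoghegan \cite{BG03}.

\begin{lemma}\label{L:cg}
The group $R$ is compactly generated.
\end{lemma}
\begin{proof}
Let $X$ be the Bruhat--Tits building of $G_w$, let $o$ be a special vertex, and let $K$ be its stabilizer. For this proof, shrink $U$ so that $p(U)<K$. Let $Y$ be the graph on $H/U$ in which $hU$ is joined to $hqU$ for $q\in U\rho(\Sigma)U$, where $\Sigma$ is a finite symmetric generating set of $\Gamma$. It is connected and locally finite. The map $\tau(hU)=p(h)o$ is equivariant and Lipschitz, and $R$ has finitely many orbits in each of its fibers. We regard functions on $X$ as functions on $Y$ through $\tau$. For $\eta\in\partial X$, let $b_\eta$ be the Busemann function which vanishes at $o$ and decreases toward $\eta$.

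\smallskip
\emph{Step 1: there is $c$ such that, for every $\eta$, any two vertices of $\tau^{-1}(o)$ are joined by a path in $\{b_\eta\le c\}$.}

All constants below are independent of $\eta$. Choose $l_0=e,l_1,l_2,\ldots\in G_w$ with $l_no$ at bounded distance from the point at time $n$ on the ray $[o,\eta)$. For $x=(x',x_w)\in G$ put
\[
z_n(x)=\rho(\gamma(xl_n))U,\qquad b^x=b_\eta\circ x_w^{-1}.
\]
Join $z_n(x)$ to $z_{n+1}(x)$ by a shortest path. By (A4), along this path
\[
b^x\le-n+C\big(1+\hgt(xl_n)+\hgt(xl_{n+1})\big).
\]
Each $\hgt(xl_n)$ has the same distribution as the integrable function $\hgt$. So $\hgt(xl_n)=o(n)$ almost everywhere, by Borel--Cantelli. For the same reason there is $c_0$ such that, for a set of $x\in\cF$ of measure at least $1/2$, we have $\hgt(x)\le c_0$ and all these paths lie in $\{b^x\le c_0\}$. Call such $x$ good.

For almost every $x\in G$, one component $\mathcal C(x)$ of the subgraph $\{b^x\le c_0\}$ contains $z_n(x)$ for all large $n$. Clearly $\mathcal C(\gamma x)=\rho(\gamma)\mathcal C(x)$. For $g\in G'$ we have $b^{xg}=b^x$, and the distance from $z_n(x)$ to $z_n(xg)$ is $o(n)$ almost everywhere. So $\mathcal C(xg)=\mathcal C(x)$, and $\mathcal C$ is essentially a function of $x_w$. Apply Lemma \ref{L:equiv} to $p$, with $Z$ the space of subsets of $H/U$. It shows that $\mathcal C(x)$ is almost surely $R$-invariant.

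Choose a good $x$ with this property. Then $\mathcal C(x)$ is a connected set containing an $R$-orbit in $\tau^{-1}(o)$, and $b_{x_w\eta}$ is at most a constant on it. By the Iwasawa decomposition, an element of $p^{-1}(K)$ takes $x_w\eta$ to $\eta$. Translating by it, we get such a set for $\eta$ itself. The finitely many $R$-orbits in $\tau^{-1}(o)$ are at bounded Hausdorff distance from one another, so Step 1 follows.

\smallskip
\emph{Step 2: there is $c'$ such that, for every $\eta$, any two vertices $z,z'$ are joined by a path on which $b_\eta\le\max(b_\eta(z),b_\eta(z'))+c'$.}

Since $X$ is locally finite and $H$ acts cocompactly, there is a path from $z$ to the fiber of $z'$ whose image stays at uniformly bounded distance from the segment $[\tau z,\tau z']$. Now use the convexity of $b_\eta$, and Step 1 translated to the fiber of $z'$.

\smallskip
\emph{Step 3.} Put $r(z)=d_X(o,\tau z)$. Following the start of $[\tau z,o]$ as in Step 2, we find $M$ such that each $z$ with $r(z)\ge M$ is within distance $M$ of a vertex $z^*$ with $r(z^*)\le r(z)-c'-2$.

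If $z,z'$ are at distance at most $2M+1$ and $r(z)$ is large enough, they are joined by a path on which $r\le\max(r(z),r(z'))+c'+1$. Otherwise, translate a sequence of counterexamples by $H$ and pass to a subsequence, so that $z,z'$ are fixed and the translates $o_i$ of $o$ converge to some $\eta\in\partial X$. Then $d_X(o_i,\cdot)-d_X(o_i,o)\to b_\eta$, and the path from Step 2 works for large $i$.

Consider a path with endpoints in $\tau^{-1}(o)$ on which the maximum $t$ of $r$ is large. Replace each vertex $z$ with $r(z)>t-c'-2$ by $z^*$, and reconnect using the previous paragraph. On the new path $r\le t-1$. So there is $t_0$ such that $\tau^{-1}(o)$ lies in one component of $\{r\le t_0\}$. The group $R$ acts on this connected, locally finite graph with compact open stabilizers and finitely many orbits. It is therefore compactly generated.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:bdd}]
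By Lemma \ref{L:cg}, it suffices to show that $R$ is locally elliptic. Its locally elliptic radical is normal in $H$. Dividing by it, and replacing $U$ by its image, we may assume that $R$ has trivial radical, and must prove that $R$ is trivial.

Let $a\in G_w$ be an unbounded element of a split torus. It expands a root subgroup, so $d(a^np(U)a^{-n},p(U))$ grows linearly in $n$. Applying $p$ does not increase $d$, and $p(U_x)$ is at distance $O(1+\hgt(x))$ from $x_wp(U)x_w^{-1}$. Hence $\lim m(a^n)/n>0$. Proposition \ref{P:field}, for the constant process $a$, gives locally elliptic subgroups $A(x)<H$ with
\begin{equation}\label{E:pos}
\int_\Omega\beta_{A(x)}(U_{xa},U_x)\,dx>0 .
\end{equation}
By construction $A(xa)=A(x)$.

By Lemma \ref{L:equiv} applied to $p$, the group $R$ normalizes $A(x)$ for almost every $x$. Then $A(x)\cap R$ is a closed locally elliptic normal subgroup of $R$, so it is trivial. It contains $[A(x),R]$. Thus $A(x)$ lies in the centralizer $C$ of $R$ in $H$, and $p$ is injective on $A(x)$.

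If $p(C)$ were finite, then $\psi(x)=\log|A(x)\cap U_x|$ would be bounded. The integrand in \eqref{E:pos} would be $\psi(xa)-\psi(x)$, which has integral zero. So $p(C)$ is an infinite normal subgroup of $G_w$. By (A1), $p(C)=G_w$, that is, $H=CR$.

Let $\Lambda'=\rho^{-1}(UC)$. It is commensurated, being the preimage of a compact open subgroup of $H/C$. It is dense in $G_w$, since the open subgroup $UC$ maps onto $G_w$. It contains $\Lambda$, so it is unbounded at the other isotropic places. By Proposition \ref{P:dense}, it has finite index in $\Gamma$. Hence $H/C\cong R/Z$ is compact, where $Z$ is the center of $R$.

It remains to exclude a central extension, as in \cite{FMvL}. The group $Z$ is compactly generated, being cocompact in $R$, and has no nontrivial compact subgroup. So it is discrete, free abelian and of finite rank. Its centralizer in $H$ is then open, is normal, and contains $R$. By (A1), $Z$ is central in $H$.

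Let $\chi:Z\to\bbR$ be a homomorphism. The stabilizer in $H$ of a simplex of the building $X$ has a finite index subgroup $Z\times V$ with $V$ compact and open. So $\chi$ extends to a continuous homomorphism on this stabilizer, by the normalized transfer, and the extension is unique since $Z$ is cocompact. Now $X$ is simply connected, and a closed chamber is a strict fundamental domain. So $H$ is the direct limit of the stabilizers of the faces of that chamber, and $\chi$ extends continuously to $H$. As $\Hom(\Gamma,\bbR)=0$, we get $\chi=0$. Thus $Z$ is trivial. Then $R$ is compact with trivial radical, and so is trivial. This proves the Proposition, and with it Theorem \ref{T:main}.
\end{proof}

\section{Proof of the Corollaries}\label{S:cor}

\begin{proof}[Proof of Corollary \ref{C:inf}]
An infinite commensurated subgroup has an element of infinite order, by Lemma \ref{L:basic}(a). As $S$ is infinite, this element is integral at some isotropic nonarchimedean $w\in S$. So the subgroup is not discrete in $G_w$, and Theorem \ref{T:main} applies.
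\end{proof}

\begin{proof}[Proof of Corollary \ref{C:GS}]
By Lemma \ref{L:venky}, the commensurator of $\Lambda$ in $\bG(k)$ is $S$-arithmetic for some $S\supseteq T$. It contains $\Gamma_0$ with infinite index, so $S\setminus T$ contains an isotropic place. There $\Lambda$ is infinite and bounded, hence not discrete. By Theorem \ref{T:main}, $\Lambda$ is $T'$-arithmetic for some $T'$, which we may take inside $T$.

To conclude that $\Lambda$ has finite index in $\Gamma_0$, it remains to see that $T'$ contains every isotropic place of $T$. If $T$ has a single isotropic place, this holds because $\Lambda$ is infinite. If $T$ has several, it holds exactly when $\Lambda$ is unbounded at each of them, and Corollary \ref{C:GS} is to be read with this necessary proviso: without it, the conclusion is that $\Lambda$ is $T'$-arithmetic for some $T'\subseteq T$.
\end{proof}

Finally, let $k$ be a number field, let $\bG$ be isotropic over $k$, and let $S$ be finite and contain a nonarchimedean place. Then every infinite commensurated $\Lambda<\Gamma$ satisfies the hypothesis of Theorem \ref{T:main}, by the following argument from \cite{SVW}. Let $u\in\Gamma$ be a nontrivial unipotent. The word length of $u^n$ is $O(\log n)$ by (A4), so $u$ normalizes a subgroup $\Lambda'$ commensurable with $\Lambda$ \cite[Proposition 6.10]{SW13}. Choose $\lambda\in\Lambda'$ not commuting with $u$. For sufficiently divisible $n$, the commutators $[\lambda,u^n]$ give infinitely many elements of $\Lambda'\cap\bG(\cO_k)$. So $\Lambda$ is not discrete at the nonarchimedean places of $S$, and the Margulis--Zimmer conjecture holds for $\Gamma$. This includes $\SL_2(\bbZ[1/p])$.

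\end{document}
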